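# Water waves that start as a graph and end in a splash

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano that a water wave can start as a graph, turn over, and then form a splash singularity. The proof is not computer-assisted. For gravity waves it works in every dimension, for periodic and for asymptotically flat surfaces, and it also produces splats. For two-dimensional periodic waves it allows any surface tension and gives an open set of initial data. If vorticity is allowed, the initial surface can be exactly flat.

## 1. Introduction

Let $d\ge2$. Let $\mathbb M$ be $\mathbb R^d$ or, in the periodic case, $(\mathbb R/\ell\mathbb Z)^{d-1}\times\mathbb R$. Write points as $x=(x',y)=(x_1,x'',y)$. A fluid of infinite depth occupies $\Omega(t)\subset\mathbb M$. Its boundary $\Gamma(t)$, with outward normal $n$, moves with the fluid, and

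$$v_t+v\cdot\nabla v=-\nabla p-ge_d,\quad \operatorname{div}v=0\ \text{ in }\Omega(t),\qquad p=\tau\operatorname{div}n\ \text{ on }\Gamma(t).\tag{1}$$

Here $g\ge0$ is gravity and $\tau\geq0$ is surface tension. We require $v,\nabla(p+gy)\in L^2$. A *water wave* is an irrotational solution.

An *immersed solution* is a smooth family of immersions $X(t):\overline\Omega\to\mathbb M$ of a fixed domain, together with smooth $v,p$ that solve (1) in the local coordinates given by $X(t)$. It is an ordinary solution while $X(t)$ is injective. Smoothness at a time of self-contact is meant in this sense. The surface *overhangs* if $n_d<0$ somewhere.

### Previous results

Castro, Córdoba, Fefferman, Gancedo and López-Fernández [1] proved that a graph can turn over. Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [2, 3] proved that a water wave can touch itself at a point (a *splash*) or along an arc (a *splat*). They included surface tension in [4]. Coutand and Shkoller [5] treated three dimensions and vorticity. These splash constructions start from surfaces that already overhang and almost touch.

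The problem of joining the two phenomena is posed in [2, 3] and stated as Conjecture 1.1 of [6], for two-dimensional periodic gravity waves.

> **Conjecture.** There is a water wave whose interface is a graph at time $0$, turns over at a time $T_1>0$, and produces a splash at a time $T_2>T_1$.

The best result towards it is the stability theorem of [6], which was designed for a computer-assisted proof and is accompanied by numerical evidence. To my knowledge the conjecture has remained open.

There are explicit zero-gravity flows that form bubbles or droplets [7], but they have infinite energy and violate the Taylor sign condition; see [8]. Recent work constructs singularities of other kinds: from angled crests [9], by collapse of an existing cavity [10], and by formation of a capillary corner [11].

### New results

**Theorem 1.** *Let $g\ge0$ and $\varepsilon>0$. Assume one of the following.*

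- **(A)** *$\tau=0$, $d\ge2$, and $\mathbb M$ is $\mathbb R^d$ or is periodic with $\ell=2\pi$.*
- **(B)** *$\tau\ge0$ is arbitrary, $d=2$, and $\mathbb M$ is periodic with $\ell=2\pi$.*

*Then there are times $0<T_1<T_2<\varepsilon$ and a finite-energy water wave, smooth on $[0,T_2]$, with these properties.*

1. *For $0\le t<T_1$, the surface is the graph of a smooth function $\eta(t)$, and $\|\eta(0)\|_{L^\infty}<\varepsilon$.*
2. *The surface has a vertical tangent at $T_1$ and overhangs for $T_1<t\le T_2$.*
3. *The surface is embedded for $t<T_2$ and touches itself at exactly one point at $T_2$.*

*There is also such a wave whose contact set is a $(d-1)$-dimensional region in a vertical hyperplane (a splat). Moreover:*

4. *In case (B), the initial data leading to 1–3 contain a nonempty open set in $C^\infty$.*
5. *In case (A) with $\mathbb M=\mathbb R^d$, the data $(\eta,v|_\Gamma)$ can be taken arbitrarily small in $H^s\times H^{s-1/2}(\mathbb R^{d-1})$, for any given $s$ below the scaling exponent $(d+1)/2$.*

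The case $d=2$, $\tau=0$, $\ell=2\pi$ is the conjecture. Our initial graphs have small height but large slope, and they are not the ones computed in [2, 6]. With vorticity no slope is needed.

**Theorem 2.** *Let $d\ge2$, $g\ge0$ and $\tau=0$. There is a smooth finite-energy solution of (1), with vorticity, that starts from the half-space $\{y<0\}\subset\mathbb R^d$ and ends in a splash at exactly one point.*

No Taylor sign condition is asserted in Theorem 2.

### Method

We use the key idea of [3, 4]: pass to coordinates in which the self-contact is invisible, solve from the touching configuration, and reverse time. There the coordinates come from a conformal square root. Here they are Lagrangian labels.

The difficulty is to keep the solution alive until it becomes a graph. We make the contact occur between two jets of width about $1$ and height $L\gg1$. Their walls are inclined at an angle of about $1/L$ to the vertical. A velocity with gradient $O(1/L)$ straightens them in unit time. We prove that the particles move on straight lines up to an error $O(L^{-3/2})$, which is smaller than the inclination.

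That thin jets move ballistically is a classical heuristic. Justifying it here requires estimates independent of the size of the domain. We obtain them in Sections 2 and 3 by Ovsyannikov's method of shrinking scales, in a Gevrey class.

## 2. A uniform elliptic estimate

"Gevrey" always means of order $3/2$. This class contains cutoff functions. For $p\in\{2,\infty\}$ put

$$[f]_{p,M}=\sup_\gamma M^{-|\gamma|}\,|\gamma|!^{-3/2}\,\|\partial^\gamma f\|_{L^p}.$$

Assume $\ell\geq1$. A connected domain $\Omega=\{\Psi<0\}$ with nonempty boundary $\Gamma=\{\Psi=0\}$ is *$M$-regular* if $[\nabla\Psi]_{\infty,M}\le M$ on $\mathbb M$ and $|\nabla\Psi|\ge1/M$ on $\Gamma$.

**In Sections 2 and 3, constants depend only on $d$ and $M$.** Norms are taken over $\Omega$. A *coefficient* is a function $c$ with $[c]_{\infty,C}\le C$ for such a constant $C$. Sums, products and derivatives of coefficients are coefficients. So is $1/c$ if $c\ge1/C$.

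Let $\dot H^1_0$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla q\|_{L^2}$, and let $\dot H^{-1}$ be its dual. Let $P=\operatorname{div}(G\nabla\,\cdot)$, where $G\ge C^{-1}I$ is a symmetric matrix of coefficients. The fields $T_{ij}=\Psi_{x_i}\partial_j-\Psi_{x_j}\partial_i$ are tangent to $\Gamma$ and span its tangent spaces uniformly.

In a ball of radius $1/C$ about any boundary point, $\Omega$ is one side of a graph with uniform bounds. Hence the Sobolev and trace inequalities are uniform. Apply the local Dirichlet estimates of [12] to $u$ minus its local mean, and sum over a cover with bounded overlap. This gives, for $k\geq1$,

$$\|\nabla u\|_{H^k}\le C_k\Big(\|Pu\|_{H^{k-1}}+\|\nabla u\|_{L^2}+\sum_{i,j}\|T_{ij}u\|_{H^k}\Big).\tag{2}$$

The last sum controls the boundary values and can be omitted if $u=0$ on $\Gamma$.

### Gevrey norms

Fix an integer $m>d/2+2$. If $L_1,\dots,L_n$ are first-order matrix differential operators whose entries are coefficients with a common bound, then

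$$\|L_1\cdots L_nf\|_{W^{m+1,p}}\le K^{n+1}n!^{3/2}[f]_{p,C}.\tag{3}$$

To see this, use the norms $\sum_\gamma R^{|\gamma|}\gamma!^{-3/2}\|\partial^\gamma f\|_{L^p}$ for $R\le R_0$, with $R_0$ small. Multiplication by a coefficient is bounded in them. Differentiation costs $C(R-R')^{-3/2}$ when the radius drops from $R$ to $R'$. Dropping it by $R_0/(2n)$ at each step proves (3).

Let $\theta\in(0,1]$ be a constant to be chosen. For a word $I$, let $D^I$ be the corresponding product of $|I|$ fields from the list $\{T_{ij},\theta\partial_i\}$. Let $\mathcal V$ be $\partial_i$ or $P$, and let $l$ be its order. Leibniz' rule gives

$$D^I\mathcal V=\sum_{I'\subset I}(\operatorname{ad}^{I'}\mathcal V)\,D^{I\setminus I'}.$$

Each iterated commutator $\operatorname{ad}^{I'}\mathcal V$ has order at most $l$ and annihilates constants. Its entries arise from those of $\mathcal V$ by applying $|I'|$ first-order operators. So (3) gives, for $|I|=n$ and $k\le m+1$,

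$$\|[D^I,\mathcal V]u\|_{H^k}\le\sum_{j=1}^n\binom njK^jj!^{3/2}\max_{|I'|\le n-j}\|\nabla D^{I'}u\|_{H^{k+l-1}},\tag{4}$$

with $K\geq1$ independent of $\theta$.

For $k\in\{m-1,m,m+1\}$ define

$$\|f\|_{k,\rho}=\sum_{n\ge0}\frac{\rho^n}{n!^{3/2}}\max_{|I|\le n}\|D^If\|_{H^k},\qquad |h|_\rho=\|h\|_{m-1,\rho}+\|h\|_{\dot H^{-1}}.$$

We will use repeatedly that

$$\binom nj\frac{j!^{3/2}(n-j)!^{3/2}}{n!^{3/2}}\le1.\tag{5}$$

Let $\rho\le\rho_0$, with $\rho_0$ small. Leibniz' rule, the algebra property of $H^k$, and (3)–(5) give

$$\|fh\|_{k,\rho}\le C\|f\|_{k,\rho}\|h\|_{k,\rho},\qquad \|cf\|_{k,\rho}\le C\|f\|_{k,\rho},\qquad \|f\|_{k,\rho}\le C[f]_{2,M}\tag{6}$$

for coefficients $c$. For $k\le m$ they also give

$$\|\nabla f\|_{k,\rho}\le C\sum_n\frac{\rho^n}{n!^{3/2}}\max_{|I|\le n}\|\nabla D^If\|_{H^k}\le C\|f\|_{k+1,\rho}.\tag{7}$$

In particular $|\operatorname{div}f|_\rho\le C\|f\|_{m,\rho}$.

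**Lemma 3.** *The constants $\theta$ and $\rho_0$ can be chosen so that, for $\rho\le\rho_0$, the solution $q\in\dot H_0^1$ of $Pq=h$ satisfies $\|\nabla q\|_{m,\rho}\le C|h|_\rho$.*

*Proof.* By Lax–Milgram and (2), $\nabla q\in H^\infty$. Put

$$Q_n=\max_{|I|\le n}\|\nabla D^Iq\|_{H^m},\quad H_n=\max_{|I|\le n}\|D^Ih\|_{H^{m-1}},\quad S_n=\sum_{j=1}^n\binom njK^jj!^{3/2}Q_{n-j}.$$

Then $Q_0\le C|h|_\rho$ and $Q_{n-1}\le S_n$. Let $|I|=n\ge1$. The constants below do not depend on $\theta$.

Suppose all letters of $I$ are tangential. Then $D^Iq=0$ on $\Gamma$ and $\|\nabla D^Iq\|_{L^2}\le CQ_{n-1}$. By (2) and (4),
$$\|\nabla D^Iq\|_{H^m}\le C(H_n+S_n).$$

Otherwise $D^I=D^{I_1}\theta\partial_iD^{I_2}$. With $u=D^{I_1}D^{I_2}q$, we have
$$D^Iq=\theta\partial_iu+\theta[D^{I_1},\partial_i]D^{I_2}q.$$
Because the $\theta\partial_i$ are letters, every word $I'$ satisfies
$$\theta\|\nabla D^{I'}q\|_{H^{m+1}}\le CQ_{|I'|+1},\qquad \theta\|D^{I'}h\|_{H^m}\le CH_{|I'|+1}.$$
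By (4), the commutator term therefore has $H^{m+1}$ norm at most $CS_n$, and $\theta\|Pu\|_{H^m}\le C(H_n+S_n)$. Also $\|\nabla u\|_{L^2}+\|T_{ij}u\|_{H^{m+1}}\le CQ_n$. Now apply (2) to $u$ with $k=m+1$.

The two cases together give $Q_n\le C(H_n+S_n)+C\theta Q_n$. Fix $\theta$ with $C\theta\le1/2$. Multiply by $\rho^n/n!^{3/2}$ and sum over $n\le N$. By (5), the weighted sum of the $S_n$ is at most $\sum_{j\ge1}(K\rho)^j$ times that of the $Q_n$, so it is absorbed if $\rho_0$ is small. Let $N\to\infty$ and use (7). ∎

With $\theta$ fixed, one more derivative costs one more letter. Maximizing $(n+1)^{3/2}(\rho'/\rho)^n$ over $n$ gives

$$\|f\|_{m+1,\rho'}\le C(\rho-\rho')^{-3/2}\|f\|_{m,\rho},\qquad \rho_0/2\le\rho'<\rho\le\rho_0.\tag{8}$$

## 3. Almost ballistic flows

A straight-line motion that almost preserves volume is close to an Euler flow.

**Proposition 4.** *There are $\delta_0,C>0$, depending only on $d$ and $M$, with the following property. Let $\Omega$ be $M$-regular and equal to $\{y<0\}$ outside a compact set. Let*
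$$X^0(t,x)=x+\xi(x)+tu(x),\qquad |t|\le2,$$
*where $\xi,u$ have compact support in $\overline\Omega$ and $[\xi]_{\infty,M},[u]_{\infty,M}\le M$. Suppose that $J^0=\det\nabla X^0\ge1/M$ and, for some $0<\delta\le\delta_0$,*

$$\|\partial_t^kJ^0\|_{\dot H^{-1}}+[\partial_t^kJ^0]_{2,M}\le\delta\qquad(k=1,2,\ |t|\leq 2).\tag{9}$$

*Then for $\tau=0$ and all sufficiently small $g\geq0$, there is an immersed solution with particle paths $X=X^0+Y$, where*

$$Y\in C^\infty([-2,2];H^\infty),\qquad Y(0)=0,\qquad \sup_t\sum_{k\le2}\|\partial_t^kY\|_{C^2}\le C\delta.$$

*It is irrotational if $\nabla X^0(0)^Tu$ is a gradient. If $\Omega$ and $X^0$ are symmetric under $x_1\mapsto-x_1$, so is $X$. The threshold for $g$ may depend on all the data.*

*Proof.* **Step 1: the equations.** Write $F=\nabla X=(\partial_jX_i)$, $J=\det F$, $A=JF^{-1}$ and $G=AF^{-T}$. A superscript $0$ refers to $X^0$. The Piola identity $\sum_j\partial_jA_{ji}=0$ gives

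$$J_t=\operatorname{div}(AX_t),\qquad J_{tt}=\operatorname{div}(AX_{tt})+\mathcal R,\qquad \mathcal R=\operatorname{div}(A_tX_t)=\operatorname{tr}(A_t\nabla X_t).\tag{10}$$

Here $A_t$ is a polynomial in $F$ and $\nabla X_t$.

Let $z_*$ be $y$ times a wide Gevrey cutoff, even in $x_1$, chosen so that $z_*=y$ on $\Gamma$. Put $z^0=z_*+\xi_d+tu_d$. Take $g\le1$ so small that $g\sup_t\|z^0\|_{m+1,\rho_0}\le\delta$. The function $z=z^0+Y_d$ equals $X_d$ on $\Gamma$. We shall solve

$$Y_{tt}=\mathcal F(t,Y,Y_t):=-F^{-T}\nabla\Pi,\qquad \operatorname{div}(G\nabla\Pi)=\mathcal R,\qquad \Pi-gz\in\dot H^1_0.\tag{11}$$

The initial data are $Y(0)=0$ and $Y_t(0)=w:=-F^0(0)^{-T}\nabla q_0$, where $q_0\in\dot H_0^1$ solves $\operatorname{div}(G^0(0)\nabla q_0)=J_t^0(0)$. By (10), this choice makes $J_t(0)=0$. By Lemma 3, $\|w\|_{m,\rho_0}\le C\delta$.

**Step 2: the nonlinearity.** Let $\rho\leq\rho_0$, and consider the ball $\|Y\|_{m+1,\rho}+\|V\|_{m,\rho}\le r$, with $r$ a small constant. We claim that $\mathcal F(t,Y,V)$ is $C$-Lipschitz from this ball to the norm $\|\cdot\|_{m,\rho}$, and that $\|\mathcal F(t,0,0)\|_{m,\rho}\le C\delta$.

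By (6), (7) and a Neumann series, $F^{-1}-(F^0)^{-1}$ and $G-G^0$ are Lipschitz into $\|\cdot\|_{m,\rho}$ and vanish at $Y=0$. The trace formula in (10) shows that $\mathcal R$ is Lipschitz into $\|\cdot\|_{m-1,\rho}$. Since $u$ is bounded, the divergence formula shows that it is Lipschitz into $\dot H^{-1}$. At $(Y,V)=0$ we have $\mathcal R=J^0_{tt}$, so $|\mathcal R|_\rho\le C\delta$ there.

The function $q=\Pi-gz$ solves
$$\operatorname{div}(G^0\nabla q)=\mathcal R-g\operatorname{div}(G\nabla z)-\operatorname{div}\big((G-G^0)\nabla q\big).$$
The last term has norm $|\cdot|_\rho$ at most $Cr\|\nabla q\|_{m,\rho}$. Lemma 3 and another Neumann series prove the claim.

**Step 3: the fixed point.** Put $\rho(t)=\rho_0(3/4-|t|/8)$. The continuous maps $U:[-2,2]\to H^m$ with
$$\|U\|_*=\sup_te^{-\omega|t|}\|U(t)\|_{m,\rho(t)}<\infty$$
form a Banach space. By interpolation they are continuous into every $H^k$. Set
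$$V(t)=w+\int_0^tU(t')\,dt',\qquad Y(t)=tw+\int_0^t(t-t')U(t')\,dt'.$$
By (8),

$$\|Y(t)\|_{m+1,\rho(t)}+\|V(t)\|_{m,\rho(t)}\le C\delta+C\Big|\int_0^t\frac{\|U(t')\|_{m,\rho(t')}}{|t-t'|^{1/2}}dt'\Big|\le C\delta+\frac{Ce^{\omega|t|}}{\sqrt\omega}\|U\|_*.$$

The same bound holds for differences, without the term $C\delta$. Choose $\omega$ large, then $C_1$ large, then $\delta_0$ small. For $\|U\|_*\le C_1\delta$, the pair $(Y,V)$ stays in the ball of Step 2, and $U\mapsto\mathcal F(t,Y,V)$ is a contraction of this set. Its fixed point solves (11) and obeys the stated bounds. The iteration preserves reflection symmetry.

For each $k\ge m$, the map $\mathcal F$ is smooth from $(t,Y,V)\in[-2,2]\times H^{k+1}\times H^k$ to $H^k$ near the solution. Hence $Y$ is smooth in time.

**Step 4: verification.** By (10) and (11), $J_{tt}=0$. Since $J_t(0)=0$, the flow is incompressible. The pressure $p=\Pi-gX_d$ vanishes on $\Gamma$, and (11) is Euler's equation. Finally,
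$$\partial_t(F^TX_t)=\nabla\big(\tfrac12|X_t|^2-\Pi\big),\qquad F^TX_t\big|_{t=0}=F^0(0)^Tu-\nabla q_0.$$
This proves the assertion on irrotationality. ∎

## 4. Two jets: proof of Theorem 1(A)

### The reference graph

Let $L\ge8$, and let $\ell\ge20$ in the periodic case. Fix the following Gevrey functions, independently of $L$ and $\ell$.

- $\beta_1\ge0$ is supported in $[1/2,5]$, and its only critical values are $0$ and $3$. It satisfies $\beta_1(r)\le r$ for $r\geq0$, with equality on $[1,2]$.
- $\beta_2:\mathbb R^{d-2}\to[0,1]$ is supported in the unit ball, and its only critical values are $0$ and $1$. Put $B=\{\beta_2=1\}$. If $d=2$, omit $\beta_2$ and $B$.
- $S$ is nondecreasing, with $S(y)=y$ for $y\le1/2$ and $S(y)=1$ for $y\ge2$.
- $f\ge0$ is supported in $[1/4,3/4]$. It satisfies $f(r)\le1+r$ on $[0,1]$, with equality exactly on a set $E$.

For a splash take $B=\{0\}$, $E=\{1/2\}$ and $f''(1/2)<0$. For a splat take $B=\{|x''|\le1/2\}$ and $E=[1/3,2/3]$. Define

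$$\beta(x')=\beta_1(|x_1|)\beta_2(x''),\qquad \sigma(y)=S(y)+\frac yL+1-S(L+2-y),\qquad \Psi=\sigma(y)-\beta(x').$$

Then $\sigma(0)=0$, $\sigma'\ge1/L$, and $\sigma=1+y/L$ on $[2,L]$. So $\Omega=\{\Psi<0\}$ is the region below the graph of $\sigma^{-1}\circ\beta$, whose height lies in $[0,L+2]$. Its closure consists of $\{y\le0\}$ and two jets
$$\mathcal J_\pm=\overline\Omega\cap\{y>0,\ \pm x_1>0\},$$
on which $1/2\le|x_1|\le5$ and $|x''|\le1$.

The domain is $M$-regular with $M$ independent of $L$ and $\ell$. Indeed, $\sigma'\ge1$ outside $[1/2,L+3/2]$. At a boundary point with $y$ in that interval, $\beta=\sigma\in[1/2,11/4]$. This range contains no critical value of $\beta$, so $|\nabla\beta|\ge c>0$ there.

### The motion

Let $\varphi=-|x_1|f(y/L)$, which is smooth on $\overline\Omega$, and put $X^0=x+(1-t)\nabla\varphi$. On $\mathcal J_\pm$, with $f$ and its derivatives evaluated at $y/L$,

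$$X^0=\Big(x_1\mp(1-t)f,\ x'',\ y-\frac{(1-t)|x_1|f'}L\Big),\qquad J^0=1-\frac{(1-t)|x_1|f''+(1-t)^2f'^2}{L^2}.$$

Elsewhere $X^0=x$. The jets have volume $O(L)$, so $[\partial_t^kJ^0]_{2,M}\le CL^{-3/2}$ for $k=1,2$. Poincaré's inequality in the $x_1$ direction gives $\|q\|_{L^2(\mathcal J_\pm)}\le5\|\nabla q\|_{L^2}$ for $q\in\dot H^1_0$. Thus (9) holds with $\delta=CL^{-3/2}$. Moreover $u=-\nabla\varphi$, so
$$\nabla X^0(0)^Tu=-\nabla\big(\varphi+\tfrac12|\nabla\varphi|^2\big).$$

For large $L$ and small $g$, Proposition 4 gives an immersed water wave $X=X^0+Y$ with $Y(0)=0$ and error $O(L^{-3/2})$. In particular, for large $L$ it satisfies the following bound with room to spare:

$$\sup_{|t|\le1}\sum_{k\le2}\|\partial_t^kY\|_{C^1}\le L^{-5/4}.\tag{12}$$

**Lemma 5.** *Let $L$ be large, independently of $\ell$. Let $X=X^0+Y$ be any smooth map on $[-1,1]\times\overline\Omega$ satisfying (12). Then each $X(t)$ is an immersion, and the following hold.*

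**(a)** *There is $t_1\in(0,1)$ such that $X(t,\Gamma)$ is a graph for $t>t_1$, has a vertical tangent at $t_1$, and overhangs for $t<t_1$.*

**(b)** *If two distinct points have the same image, one lies in $\mathcal J_+$ and the other in $\mathcal J_-$.*

**(c)** *If $Y(0)=0$, then $X(t)$ is injective for $0<t\le1$. The set of double points of $X(0)$ is $\{0\}\times B\times\{Lr-(1+r)/L:r\in E\}$.*

*Proof.* We have $\nabla X=I+O(1/L)$, so $X(t)$ is an immersion.

(a) An outward normal is $N=\operatorname{cof}(\nabla X)\nabla\Psi$. Since $X^0(1)$ is the identity,
$$N_d(1,x)=\sigma'(y)+O(L^{-5/4})\ge\frac1{2L}.$$
Since $\partial_t\nabla X=O(1/L)$ and $\partial_t^2\nabla X=O(L^{-5/4})$, we have $\partial_t^2N_d=O(L^{-5/4})$. Suppose that $N_d(\cdot,x)\le0$ at some time. The mean value theorem then gives

$$\partial_tN_d(t,x)\ge\frac1{4L}-CL^{-5/4}>0\qquad\text{for all }|t|\le1.\tag{13}$$

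At $x=(1+y/L,0,y)$ with $2\le y\le L$, we have $\nabla\Psi=(-1,0,1/L)$. Hence
$$N_d(0,x)=\frac{1-f'(y/L)}{L}+O(L^{-5/4}).$$
This is negative somewhere, because $f(1/4)=0$ and $f(1/2)=3/2$.

Outside a compact subset of $\Gamma$ we have $N_d\ge1/2$. So there is a last time $t_1\in(0,1)$ at which $N_d\le0$ somewhere, and then $\min N_d(t_1)=0$. By (13) the surface overhangs at all earlier times. For $t>t_1$, the map $x'\mapsto X'(t,x',\sigma^{-1}(\beta(x')))$ is a local diffeomorphism that differs from the identity by a bounded function. It is therefore a diffeomorphism, and the surface is a graph.

(b) On an $M$-regular domain, the Lipschitz constant of a function for the distance of $\mathbb M$ is at most $C$ times its $C^1$ norm. For nearby points this follows from the local graph structure, and for distant points from the sup norm. So $Y$ and $X_d^0-y$ have Lipschitz constant $O(1/L)$.

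On $\overline\Omega\setminus\mathcal J_\mp$ we have $X_1^0-x_1=\mp(1-t)f(y/L)$, which also has Lipschitz constant $O(1/L)$. Hence $X(t)$ is injective on each of these two sets.

(c) At a point of $\mathcal J_+$ where $f(y/L)>0$,
$$x_1\ge\beta(x')\ge\sigma(y)=1+y/L\ge f(y/L).$$
Thus $X_1(0)\ge0$ on $\mathcal J_+$. Equality holds exactly when $y/L\in E$, $x''\in B$ and $x_1=1+y/L$. These points lie on $\Gamma$.

Where $f\ge1/4$, we have $\partial_tX_1\ge1/4-L^{-5/4}>0$. Where $f\le1/4$, we have $X_1\ge1/4-L^{-5/4}>0$ for $0\le t\le1$. Therefore $0<X_1\le6$ on $\overline{\mathcal J_+}$ for $0<t\le1$. Likewise $-6\le X_1<0$ on $\overline{\mathcal J_-}$. Since $\ell\ge20$, part (b) gives injectivity.

At $t=0$ the map is mirror symmetric and $f'=1$ on $E$. This gives the stated double points. ∎

### Reversal and scaling

Fix $L$ large. If $X$ solves (1) with parameters $(g_0,\tau_0)$ and period $\ell$, then

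$$\lambda X(1-t/\mu,\cdot)\ \text{ solves (1) with }\ g=\lambda\mu^{-2}g_0,\quad\tau=\lambda^3\mu^{-2}\tau_0,\quad\text{and period }\lambda\ell.\tag{14}$$

Choose $\lambda\le\pi/10$ with $\lambda(L+3)<\varepsilon$. In the periodic case take $\ell=2\pi/\lambda$. Then choose $\mu<\varepsilon$ so small that $g_0=g\mu^2/\lambda$ is allowed in Proposition 4. Lemma 5 gives statements 1–3 and the splat, with $T_1=\mu(1-t_1)$ and $T_2=\mu$.

For statement 5, take $\mu=c\sqrt\lambda$ with $c$ small and fixed. Then $g_0=c^2g$, so the unscaled solution does not depend on $\lambda$. Its height function and velocity trace at $t=1$ belong to $H^\infty$. For $s\geq1/2$, the scaled data have norm $O(\lambda^{(d+1)/2-s})$ in $H^s\times H^{s-1/2}$. Let $\lambda\to0$.

This proves Theorem 1(A), and with it the conjecture. ∎

## 5. Surface tension and stability: proof of Theorem 1(B)

We now fix one solution and perturb it, so constants may depend on that solution. We use a Nash–Moser argument with a "good unknown", as Lannes [14] did for graphs. We work in conformal variables, which do not see self-contact.

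### Conformal formulation

Let $H$ be the Hilbert transform on $\mathbb T=\mathbb R/2\pi\mathbb Z$, with symbol $-i\operatorname{sgn}k$, and let $\Lambda=H\partial_\alpha$. For real functions $h,\psi$ of $(t,\alpha)$, put

$$Z=\alpha+Hh+ih,\quad \Phi=\psi-iH\psi,\quad W=\frac{\Phi_\alpha}{Z_\alpha},\quad j=|Z_\alpha|,\quad \kappa=\frac1j\operatorname{Im}\frac{Z_{\alpha\alpha}}{Z_\alpha}.$$

Both $Z$ and $\Phi$ extend holomorphically to the lower half-plane. Suppose $Z_\alpha\ne0$ on its closure. Then $Z$, with velocity $\overline W$, is an immersed water wave when the kinematic and Bernoulli conditions hold:

$$\begin{aligned}\mathcal A_1&:=\operatorname{Im}(Z_t\overline{Z_\alpha})-\Lambda\psi=0,\\ \mathcal A_2&:=\psi_t-\operatorname{Re}(WZ_t)+\tfrac12|W|^2+gh-\tau\kappa=0.\end{aligned}\tag{15}$$

Define $\partial_s=j^{-1}\partial_\alpha$ and

$$\mathcal B=\frac{\overline W-Z_t}{Z_\alpha},\quad b=\operatorname{Re}\mathcal B,\quad \mathcal C=(W_t+\mathcal BW_\alpha-ig)Z_\alpha,\quad a=-\frac{\operatorname{Im}\mathcal C}j-\tau\kappa^2.$$

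Direct calculation gives

$$\mathcal A_1=-j^2\operatorname{Im}\mathcal B,\qquad\partial_\alpha\mathcal A_2=\operatorname{Re}\mathcal C-\tau\kappa_\alpha.\tag{16}$$

On a solution with $\tau=0$, the function $a$ is the Taylor coefficient $-\partial_np$.

**Proposition 6.** *Let $(h^0,\psi^0)$ be a smooth solution of (15) on $[-1,1]$ with $g=\tau=0$, $j>0$ and $a>0$. Fix $t_0\in[-1,1]$ and a $C^\infty$ neighbourhood of this solution. For all small $g,\tau\ge0$ and all data at $t_0$ sufficiently close to $(h^0,\psi^0)(t_0)$ in $C^\infty$, system (15) has a solution on $[-1,1]$ in that neighbourhood.*

*Proof.* We use Hamilton's implicit function theorem with quadratic error [13, Theorem III.3.3.1], in the following form.

> Let $\mathcal A(U,\nu)$ be a smooth tame map between tame Fréchet spaces, defined near a zero $(U_0,\nu_0)$. Suppose there are smooth tame maps $\mathcal V(U,\nu)k$, linear in $k$, and $\mathcal Q(U,\nu)\{\cdot,\cdot\}$, bilinear, such that $D_U\mathcal A\,\mathcal Vk=k+\mathcal Q\{\mathcal A,k\}$. Then $\mathcal A(\cdot,\nu)$ has a zero in any given neighbourhood of $U_0$, for all $\nu$ sufficiently near $\nu_0$.

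Grade $C^\infty([-1,1]\times\mathbb T)$ by $\|U\|_n=\max_{2i+k\le n}\sup|\partial_t^i\partial_\alpha^kU|$. Extension in $t$ and Fourier series show that this is a tame space. Take $U=(h,\psi)$. Let $\nu$ consist of $g$, a real parameter whose square is $\tau$, and the data. Let $\mathcal A=(\mathcal A_1,\mathcal A_2,U(t_0)-\text{data})$. This map is built from $H$, derivatives, restriction and smooth pointwise operations, so it is smooth tame.

**Step 1: linearization.** Given real $\zeta,\chi$, put $\Xi=(H+i)(\zeta/j)$ and $\Theta=\chi-iH\chi$. Consider the variation
$$\dot Z=Z_\alpha\Xi,\qquad\dot\Phi=\Phi_\alpha\Xi+\Theta.$$
Both functions are holomorphic. The first has imaginary mean and the second has real mean. So they are induced by $\dot h=\operatorname{Im}\dot Z$ and $\dot\psi=\operatorname{Re}\dot\Phi$. We have
$$\dot W=W_\alpha\Xi+\Theta_\alpha/Z_\alpha,\qquad \dot\kappa=\kappa_\alpha\operatorname{Re}\Xi+(\partial_s^2+\kappa^2)\zeta.$$
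Differentiating (15) gives

$$\begin{aligned}\dot{\mathcal A}_1&=\partial_t\operatorname{Im}(\dot Z\overline{Z_\alpha})+\partial_\alpha\operatorname{Im}\big((W-\overline{Z_t})\dot Z\big)-\Lambda\chi,\\ \dot{\mathcal A}_2&=\chi_t+\operatorname{Re}(\mathcal B\Theta_\alpha)+\operatorname{Re}(\mathcal C\Xi)-\tau\dot\kappa.\end{aligned}$$

By (16), these become

$$\begin{aligned}\dot{\mathcal A}_1&=\big[(j\zeta)_t+(bj\zeta)_\alpha-\Lambda\chi\big]+(\mathcal A_1\operatorname{Re}\Xi)_\alpha,\\ \dot{\mathcal A}_2&=\big[\chi_t+b\chi_\alpha+a\zeta-\tau\partial_s^2\zeta\big]+(\partial_\alpha\mathcal A_2)\operatorname{Re}\Xi-j^{-2}\mathcal A_1\Lambda\chi.\end{aligned}\tag{17}$$

The terms outside the brackets are bilinear in $\mathcal A$ and $(\zeta,\chi)$, so they are admissible quadratic errors. Under our standing assumption that $Z_\alpha\neq0$ on the closed half-plane, which is an open condition, the substitution is tamely invertible at each time, by $\Xi=\dot Z/Z_\alpha$ and $\Theta=\dot\Phi-\Phi_\alpha\Xi$. It therefore suffices to solve the Cauchy problem for the bracketed system by a smooth tame operator.

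**Step 2: arclength.** Let $l(t)$ be the mean of $j$, and change variable to $r=l^{-1}\int_0^\alpha j$. Then $\partial_s=l^{-1}\partial_r$. The Hilbert transforms in $\alpha$ and in $r$ differ by the operator
$$\chi\mapsto\frac1\pi\int_{\mathbb T}\log\left|\frac{\sin\frac12(\alpha(r)-\alpha(r'))}{\sin\frac12(r-r')}\right|\chi_r(r')\,dr',$$
whose kernel is smooth. So the bracketed system takes the form

$$\begin{aligned}\zeta_t+c\zeta_r+e\zeta-l^{-1}\Lambda\chi-\mathcal S\chi&=f_1,\\ \chi_t+c\chi_r+a\zeta-\tau l^{-2}\zeta_{rr}&=f_2.\end{aligned}\tag{18}$$

Now $\Lambda=|\partial_r|$, and $\mathcal S$ has a smooth kernel. Work near $U_0$, where $j$ and $a$ are bounded below and $\tau\leq1$. The product and composition estimates bound the spatial $C^k$ norms of $c$, $e$, $a$, the kernel, and the change of variable and its inverse by $C_k(1+\|U\|_{k+n_0})$, with $n_0$ fixed.

**Step 3: energy.** Put
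$$\mathcal E(\zeta,\chi)^2=\int_{\mathbb T}\big(a\zeta^2+\tau l^{-2}\zeta_r^2+l^{-1}\chi\Lambda\chi\big)dr+\Big(\int_{\mathbb T}\chi\,dr\Big)^2.$$
Uniformly in $\tau$, we have $\mathcal E\simeq\|\zeta\|_{L^2}+\sqrt\tau\|\zeta_r\|_{L^2}+\|\chi\|_{H^{1/2}}$.

In $\frac d{dt}\mathcal E^2$, the two terms $\pm2l^{-1}\int(a\zeta-\tau l^{-2}\zeta_{rr})\Lambda\chi$ cancel. The transport terms in $\zeta$ are bounded after integration by parts. For the transport term in $\chi$,
$$\Big|\int c\chi_r\Lambda\chi\Big|=\frac12\Big|\int\chi_r[c,H]\chi_r\Big|\le C\|\chi\|_{L^2}^2,$$
because $[c,H]$ has a smooth kernel. The remaining terms are bounded directly. Hence $|\mathcal E'|\le C\mathcal E+C\mathcal E(f_1,f_2)$.

Let $\mathcal E_k=\sum_{i\le k}\mathcal E(\partial_r^i\zeta,\partial_r^i\chi)$. The operators $l^{-1}\Lambda$ and $\tau l^{-2}\partial_r^2$ commute with $\partial_r$. The commutators of $\partial_r^k$ with $c\partial_r$, $e$ and $\mathcal S$ lose no derivatives relative to $\mathcal E_k$. The term $[\partial_r^k,a]\zeta$ contains at most $k-1$ derivatives of $\zeta$, so its $H^{1/2}$ norm is also controlled. Interpolation gives
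$$|\mathcal E_k'|\le C_k\big(\mathcal E_k+\|U\|_{k+n_1}\mathcal E_0+\|(f_1,f_2)\|_{H^{k+1}}\big),$$
with $n_1$ independent of $k$ and all constants independent of $\tau$.

The same one-sided estimates hold if a small dissipative multiple of $\partial_r^4$ is added to both equations, with sign chosen according to the direction of time. Letting it tend to zero gives a smooth solution of (18). The estimate for $\mathcal E$ gives uniqueness.

Apply Gronwall's inequality, first for $\mathcal E_0$ and then for $\mathcal E_k$, and return to the variable $\alpha$. This gives tame bounds for all spatial derivatives. The bracketed equations express one time derivative through at most two spatial derivatives. Induction and interpolation then give
$$\|(\zeta,\chi)\|_n\le C_n\big(\|\mathbf f\|_{n+n_2}+\|U\|_{n+n_2}\|\mathbf f\|_{n_2}\big),$$
where $\mathbf f$ denotes the right-hand side and the data, and $n_2$ is fixed. By the resolvent identity the solution operator is continuous in $(U,\nu)$. A continuous tame inverse of a smooth tame family of linear maps is smooth tame [13, Theorem II.3.1.1]. Hamilton's theorem now applies. ∎

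### Completion of the proof

Take the solution $X$ of Section 4 with $d=2$, $g=\tau=0$ and $\ell=2\pi/\lambda$. With the metric pulled back by $X(t)$, the set $\overline\Omega\cup\{y=-\infty\}$ is conformally a closed disc. Uniformizing it gives $\lambda X(t)=Z^0(t)\circ R(t)$, where $R(t)$ is a diffeomorphism onto the closed lower half-cylinder. Normalize so that $Z^0-\alpha$ has imaginary mean.

The function $\operatorname{Im}R$ solves a Dirichlet problem with coefficients smooth in $t$. So $R$ is smooth in $(t,x)$, with bounded derivatives. Since $v\in L^2$, the circulation vanishes and the potential is periodic and bounded. We obtain a smooth solution of (15), with $Z^0_\alpha$ bounded away from zero on the closed half-plane.

Its pressure is bounded, vanishes on the boundary, and satisfies $\Delta p=-|\nabla v|^2\not\equiv0$. The maximum principle and Hopf's lemma give $a>0$, as in Wu [15]. So Proposition 6 applies.

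For each nearby solution $Z$, put $\widetilde X=\lambda^{-1}Z\circ R$. By the maximum principle, $\widetilde X$ is as close to $X$ as we wish in any $C^k$ norm. In particular it satisfies (12).

**Splash and splat.** Take $t_0=0$ and leave the data unchanged. Then $\widetilde X(0)=X^0(0)$, so all of Lemma 5 applies, for all small $(g_0,\tau_0)$. Given $(g,\tau)$, choose $\mu$ in (14) so small that $g_0=g\mu^2/\lambda$ and $\tau_0=\tau\mu^2/\lambda^3$ are allowed. This proves statements 1–3 and the splat.

**Openness.** Take the splash case and $t_0=1$, and let the data vary. Let $x^\pm$ be the two labels that meet under $X(0)$. The proof of Lemma 5(c) shows that $\pm X_1>0$ on $[0,1]\times\overline{\mathcal J_\pm}$, except at $(0,x^\pm)$.

Near the contact, the two walls are graphs over the vertical axis. Their horizontal gap $\gamma(t,y)$ satisfies, at the contact,
$$\gamma=\gamma_y=0,\qquad\gamma_{yy}>0,\qquad\gamma_t>0,$$
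because $f''(1/2)<0$ and $f(1/2)>0$.

For $\widetilde X$ close to $X$, the implicit function theorem shows that the gap has a unique local minimum in $y$. This minimum vanishes at one time $t_*$ near $0$ and is positive afterwards. By compactness and Lemma 5(b), there are no other double points for $t_*\le t\le1$. Lemma 5(a) still applies, and $t_*<t_1$ because the overhang at $t=0$ is strict.

Conformal data depend continuously in $C^\infty$ on the graph and the boundary potential. Applying (14) with $\mu$ small proves statement 4. ∎

## 6. A flat initial surface: proof of Theorem 2

Let $\Omega=\{y<0\}\subset\mathbb R^d$. Choose a Gevrey function $k(r,x'')$, supported in $[1,3]\times\{|x''|\le1\}$, with two properties:

- $\int k\,dr=0$ for every $x''$;
- on $r\ge1$, the function $r-k$ is nonnegative and vanishes only at $(2,0)$, where its Hessian is positive definite.

Let $0\le\chi\le1$ be a Gevrey cutoff equal to $1$ near $0$. We aim two submerged jets at each other:
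$$u=\chi(y/L)\,k(|x_1|+y,x'')\,(-\operatorname{sgn}x_1,0,1),\qquad X^0=x+tu.$$
On $\overline\Omega$, the field $u$ vanishes for $|x_1|\le1$, and its support has volume $O(L)$. Since $\nabla u$ has rank at most one,
$$J^0=1+t\operatorname{div}u=1+tL^{-1}\chi'k.$$
By the zero-mean condition, $L^{-1}\chi'k$ is the $x_1$-derivative of a function with $L^2$ norm $O(L^{-1/2})$. So (9) holds with $\delta=CL^{-1/2}$. Proposition 4 gives a mirror-symmetric immersed solution $X=X^0+Y$, with $X(0)$ the identity.

On $\{x_1\ge0\}$, use the coordinates $(r,x'',y)$ with $r=x_1+y$. The map $X^0$ fixes $r$ and $x''$, and sends $y$ to $y+t\chi k$, whose $y$-derivative is $J^0\ge1/2$. Hence $X^0$ is bi-Lipschitz there, uniformly in $L$, and $X$ is injective there for large $L$. By symmetry, $X(t)$ is injective as long as $X_1>0$ on $\{x_1>0\}$.

For $0<x_1\le1$ we have $X_1\ge x_1/2$, because $Y_1$ is odd in $x_1$ and has small gradient. For $x_1\ge1$ and $t\ge0$,
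$$X_1^0\ge x_1-t\max\{k(x_1+y,x''),0\},$$
with equality near $x^*=(2,0,0)$. The right side does not depend on $L$, and for $t\leq2$ it is at least $1$ outside a compact set. For $t\le1$ it is positive except at $(t,x)=(1,x^*)$. At that point $X_1^0=0$, $\partial_tX_1^0=-2$ and $\partial_yX_1^0=-1$, and $X_1^0$ has a nondegenerate minimum in $x'$.

Since $Y\to0$ in $C^2$ as $L\to\infty$, the implicit function theorem shows that $\min_{x_1\geq1}X_1$ first vanishes at a time near $1$, and at a single point. That point lies on $\Gamma$ because $\partial_yX_1<0$. It meets its mirror image, and there is no other double point. Rescaling time gives any prescribed $g$. ∎
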